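\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[$K3$ surfaces as linear sections of Grassmannians]
{General $K3$ surfaces as linear sections of Grassmannians and syzygy schemes
of canonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

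\begin{abstract}
Mukai showed that a general $K3$ surface of genus $8$, $9$, $10$ or $12$ is the
intersection of a Grassmannian with a linear space. We extend this to every
composite genus $g\geq 8$ and every factorization $g=rs$ with $r,s\geq 2$: the
ideal of the surface is generated by the Pl\"ucker quadrics of its Mukai bundle
of rank $r$. We deduce that the ideal of a general canonical curve of genus $rs$
is the sum of the ideals of finitely many Segre varieties
$\PP^{r-1}\times\PP^{s-1}$. In even genus these can be taken to be the scrolls
of the minimal pencils. This completes the determination of the linear syzygy
schemes of general canonical curves and general $K3$ surfaces. The proof
degenerates the surface, together with its Mukai bundle, to the tangent
developable of a rational normal curve.
\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}\label{linear section}
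Let $X\subset\PP(V)$ be a complex projective variety embedded by
$V=H^0(X,L)$. Let $E$ be a globally generated vector bundle of rank $r$ with
$\det E=L$, and put $U=H^0(E)$. We say that $E$ \emph{presents $X$ as a linear
section} of the Grassmannian $\Gr(U,r)$ of $r$-dimensional quotients of $U$ if
the determinant map $\lambda:\bigwedge^rU\to V$ is surjective and carries the
Pl\"ucker ideal onto the homogeneous ideal $I_X$. In that case
$$X=\Gr(U,r)\cap\PP(V)\subset\PP({\textstyle\bigwedge^r}U)$$
as schemes.
\end{definition}

Let $(X,L)$ be a $K3$ surface of genus $g$, so that $L$ is primitive and ample
with $L^2=2g-2$. If $\Pic(X)=\mathbb ZL$, then each factorization $g=rs$ gives a
unique stable bundle on $X$ with Mukai vector $(r,L,s)$, called the
\emph{Mukai bundle}. For $(r,s)=(2,4)$, $(3,3)$, $(2,5)$ and $(3,4)$, Mukai's
models show that this bundle presents a general $X$ as a linear section
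(\cite{Muk88}, \cite{Muk89}, see also \cite{BKM25}). In these four cases $X$ is
a transverse linear section of a Fano variety lying in the Grassmannian.

Mukai bundles exist in every composite genus, and one can ask whether they
always supply the equations of $X$. Beyond genus $12$ there is no intermediate
Fano variety, and the intersection in Definition \ref{linear section} has
negative expected dimension. To our knowledge the question has been open in this
range. Our first result answers it for the general surface.

\begin{theorem}[see Theorem \ref{K3}]\label{K3 intro}
Let $g=rs\geq 8$ with $2\leq r\leq s$, and let $(X,L)$ be a general $K3$ surface
of genus $g$. Then the Mukai bundle of rank $r$ presents $X$ as a linear section
$$X=\Gr(\CC^{r+s},r)\cap\PP^g.$$
In particular, for $g=2k\geq 8$ the ideal of $X$ is generated by the $4\times4$
Pfaffians of a skew-symmetric $(k+2)\times(k+2)$ matrix of linear forms.
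\end{theorem}

A general curve of large genus does not lie on a $K3$ surface, but Theorem
\ref{K3 intro} has consequences for it. The quadrics through a canonical curve
$C$ are spanned by the quadrics of rank at most four coming from pencils of
degree $g-1$. This was proved by Andreotti and Mayer \cite{AM67} for general
curves and by Green \cite{Gre84} for all non-hyperelliptic curves. Those pencils
move in a family of dimension $g-4$. When $C$ is general of genus $g=rs$, there
are only finitely many line bundles $B$ with $h^0(B)=s$ and $h^1(B)=r$. For each
of them the Petri map
$$H^0(K_C\otimes B^{-1})\otimes H^0(B)\to H^0(K_C)$$
is an isomorphism, so $C$ lies on a Segre variety
$\Sigma_B\cong\PP^{r-1}\times\PP^{s-1}$ in $\PP^{g-1}$. We show that this finite
collection is enough.

\begin{theorem}[see Theorem \ref{curves}]\label{curves intro}
Let $g=rs\geq 8$ with $2\leq r\leq s$, and let $C\subset\PP^{g-1}$ be a general
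canonical curve of genus $g$. Then
$$I_C=\sum_{B\in W^{s-1}_{g-1+s-r}(C)}I_{\Sigma_B}.$$
In particular, for $g=2k\geq 8$ the curve is the ideal-theoretic intersection of
the scrolls swept out by its pencils of minimal degree $k+1$.
\end{theorem}

The $p$-th syzygy scheme $\operatorname{Syz}_p(C)$ is cut out by the quadrics
that occur in the linear syzygies $K_{p,1}(C,K_C)$ (see Definition
\ref{syzygy scheme}). These schemes have been studied by Ehbauer \cite{Ehb94},
by von Bothmer \cite{vB07a}, \cite{vB07b}, and by Aprodu, Bruno and Sernesi
\cite{ABS19}, who use $\operatorname{Syz}_2(C)$ to characterize bielliptic
curves. By Voisin's theorem \cite{Voi02}, \cite{Voi05}, the linear strand of a
general curve ends at $p=\lfloor g/2\rfloor-1$, and Kemeny \cite{Kem} showed
that it is spanned by syzygies of minimal rank. Voisin's theorem and duality
determine all the schemes $\operatorname{Syz}_p(C)$ except the last one in even
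genus. That case is not formal: in genus $6$ the last syzygy scheme is a del
Pezzo surface. Theorem \ref{curves intro} settles it.

\begin{corollary}[see Corollary \ref{syz}]
Let $Y$ be a general canonical curve or a general $K3$ surface of genus
$g\geq5$, $g\neq6$. Then $\operatorname{Syz}_p(Y)=Y$ ideal-theoretically for all
$1\leq p\leq\lfloor g/2\rfloor-1$.
\end{corollary}

Theorem \ref{K3 intro} amounts to a lower bound for the number of independent
Pl\"ucker quadrics on $\PP^g$, and such a bound can be checked on a
degeneration. We use the tangent developable $T$ of the rational normal curve of
degree $g$. The idea of treating $T$ as a degenerate $K3$ surface is due to
O'Grady and to Buchweitz and Schreyer (see \cite{Eis92}, where the equations of
$T$ are also discussed). For $r=2$, its link with the Wronskian is central to
the proof of the generic Green conjecture in \cite{AFPRW19}. We show that in
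every rank the Wronskian defines a vector bundle on $T$ that deforms to the
Mukai bundle. The action of $\SL_2$ then reduces the count of quadrics to a
comparison of signs. To pass to curves we use the correspondence between linear
series on $C\subset X$ and subspaces of $H^0(E)$, due to Lazarsfeld \cite{Laz86}
and used in this form by Voisin \cite{Voi02}.

The bound $g\geq 8$ is sharp (see Remark \ref{sharp}). Our method applies only
to general surfaces and curves. It does not decide whether Theorem
\ref{K3 intro} holds for every surface of Picard rank one.

\section{Preliminaries on degeneration of $K3$ surfaces and Mukai bundles to
tangent developables}

Let $g\geq3$. Let $V=H^0(\PP^1,\OO(g))$ be the space of polynomials in $z$ of
degree at most $g$, with basis $x_i=z^i$. The evaluation functionals form a
rational normal curve $\Gamma$ in $\PP(V)=\operatorname{Proj}\Sym V$. Let $T$ be
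the union of its tangent lines, with the reduced structure, and let
$L=\OO_T(1)$.

Identify $V^*$ equivariantly with binary forms of degree $g$, so that $\Gamma$
consists of $g$-th powers. Then $T$ is the image of the injective morphism
$$\nu:S=\PP^1\times\PP^1\to\PP(V),\qquad (x,y)\mapsto(t-x)^{g-1}(t-y).$$
The fibres of the first projection $p:S\to\PP^1$ map to the tangent lines, the
diagonal maps to $\Gamma$, and $L^2=2g-2$.

\begin{lemma}\label{local}
The surface $T$ is covered by the $\SL_2$-translates of an affine chart
$\operatorname{Spec}\CC[u,w^2,w^3]$. There is an exact sequence
\begin{equation}\label{normalization}
0\to\OO_T\to\nu_*\OO_S\xrightarrow{D}\Omega_\Gamma\to0,
\end{equation}
and $D(p^*h)=-\frac1g\,dh$ for every local function $h$ on $\PP^1$. Moreover
$\omega_T\cong\OO_T$ and $H^1(\OO_T)=0$.
\end{lemma}

\begin{proof}
On the chart of monic forms put $x=u-\frac1g w$ and $y=u+\frac{g-1}{g}w$. Then
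$$(t-x)^{g-1}(t-y)=(t-u)^g+\sum_{i\geq2}c_iw^i(t-u)^{g-i}$$
for constants $c_i$. We have $c_2,c_3\neq0$, since the second and third power
sums of the numbers $-1,\dots,-1,g-1$ are nonzero. So the coefficients of the
form generate $\CC[u,w^2,w^3]$. It follows that $\nu_*\OO_S/\OO_T$ is the
conormal bundle $\Omega_\Gamma$ of the diagonal, and that
$Df=\partial_wf|_{w=0}\,du$. This gives \eqref{normalization} and the formula
for $D(p^*h)$. The sequence shows that $H^1(\OO_T)=0$. Finally, on the chart
$\omega_T$ is generated by
$du\wedge dw/w^2=dx\wedge dy/(x-y)^2$, which is $\SL_2$-invariant.
\end{proof}

Now let $g=rs$ with $r,s\geq1$. Put $n=r+s$ and $U=H^0(\PP^1,\OO(n-1))$. The
Wronskian is an equivariant surjection $\lambda:\bigwedge^rU\to V$, given by
\begin{equation}\label{wronskian}
\lambda(z^{a_1}\wedge\dots\wedge z^{a_r})
=\prod_{i<j}(a_j-a_i)\cdot x_{a_1+\dots+a_r-\binom r2}.
\end{equation}
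It does not vanish on any nonzero decomposable tensor.

Let $e_i(x)\in U^*$ be the functional $h\mapsto h^{(i)}(x)$. Let
$F_j\subset U^*\otimes\OO_{\PP^1}$ be the homogeneous subbundle spanned by
$e_0,\dots,e_{j-1}$, so that $F_0=0$ and $F_1\cong\OO(1-n)$. The transpose of
$\lambda$ sends evaluation at $x$ to $e_0\wedge\dots\wedge e_{r-1}$, whose
derivative is $e_0\wedge\dots\wedge e_{r-2}\wedge e_r$. Hence the linear
embedding $\PP(V)\subset\PP(\bigwedge^rU)$ sends the tangent line at $x$ to the
pencil of subspaces between $F_{r-1}(x)$ and $F_{r+1}(x)$. Thus
$T\subset\Gr(U,r)$. Let $E_0$ be the restriction to $T$ of the universal
quotient bundle. It is globally generated and $\det E_0=L$.

\begin{proposition}\label{bundle}
We have $H^0(E_0)=U$ and $H^1(E_0)=H^2(E_0)=0$, and $E_0$ is simple. In
particular, taking $r=1$, we have $H^0(L)=V$ and $H^1(L)=H^2(L)=0$.
\end{proposition}

\begin{proof}
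Put $\Lambda=E_0^\vee\subset U^*\otimes\OO_T$. Tensoring \eqref{normalization}
with $\Lambda$ gives
$$0\to\Lambda\to\nu_*\nu^*\Lambda\to F_r\otimes\Omega_\Gamma\to0.$$
The quotient $\nu^*\Lambda/p^*F_{r-1}$ is a line bundle of degree $-1$ on the
fibres of $p$, so $Rp_*\nu^*\Lambda=F_{r-1}$. Since $\nu$ is a homeomorphism
onto $T$, we may push the sequence forward by $p$ as a sequence of sheaves of
vector spaces. By Lemma \ref{local}, $H^*(T,\Lambda)$ is the hypercohomology on
$\PP^1$ of the complex
$$F_{r-1}\xrightarrow{\ d\ }F_r\otimes\Omega_{\PP^1},$$
placed in degrees $0$ and $1$. Locally
$d(\sum f_ie_i)=\sum(f_i'+f_{i-1})e_i\,dx$. Solving for $f_{r-2},\dots,f_0$ in
turn, we see that $d$ is injective and that $F_1\otimes\Omega_{\PP^1}$ maps
isomorphically to its cokernel. Therefore
$$H^i(T,\Lambda)\cong H^{i-1}(\PP^1,\OO(-n-1)).$$
Serre duality gives $h^0(E_0)=n$ and $H^1(E_0)=H^2(E_0)=0$. The map
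$U\to H^0(E_0)$ is injective because the $e_0(x)$ span $U^*$, so it is an
isomorphism.

An endomorphism of $E_0$ is determined by its action on $U$. The transpose
$\theta$ of that action preserves $\Lambda|_\Gamma=F_r$ and commutes with $d$.
For $j\leq r$ we have
$F_{j-1}=\{\sigma\in F_j: d\sigma\in F_j\otimes\Omega_{\PP^1}\}$, so $\theta$
preserves $F_1$. It acts on this line bundle by a constant, and hence is a
scalar.
\end{proof}

We need to know that $T$ is a limit of primitively polarized $K3$ surfaces. For
lack of a reference we include a proof.

\begin{proposition}\label{smoothing}
The Hilbert scheme of $\PP(V)$ is smooth at $[T]$. A general point of the
component through $[T]$ is a general $K3$ surface of genus $g$.
\end{proposition}

\begin{proof}
In the chart of Lemma \ref{local}, $T$ is the hypersurface
$f=\eta^2-\xi^3=0$, with $\xi=w^2$ and $\eta=w^3$. Write $\Theta_T$ for the
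tangent sheaf and $\mathcal T^1=\mathcal Ext^1(\Omega_T,\OO_T)$.

\smallskip\noindent\textit{Abstract deformations.}
The group $H^2(\Theta_T)$ is dual to $\operatorname{Hom}(\Theta_T,\OO_T)$. An
element of the latter is a rational form $a\,du+b\,dw$ that pairs regularly with
the derivations $\partial_u$, $w\partial_w$ and $w^2\partial_w$. So $a$, $bw$
and $bw^2$ lie in $\CC[u,w^2,w^3]$, which forces $b\in\CC[u,w]$. The form is
then regular on $S$, hence zero. Thus $H^2(\Theta_T)=0$.

In the chart, $\mathcal T^1=\OO_T/(\xi^2,\eta)\cdot f^\vee$. So $\mathcal T^1$
is an extension of two homogeneous line bundles on $\Gamma$, generated by
$f^\vee$ and $\xi f^\vee$. For the torus that gives $u$ and $w$ weight $1$,
these generators have weights $-6$ and $-4$. The generator $\partial_u$ of
$\Theta_\Gamma=\OO_{\PP^1}(2)$ has weight $-1$. Hence we have
$$0\to\OO_{\PP^1}(8)\to\mathcal T^1\to\OO_{\PP^1}(12)\to0.$$
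By the local-to-global spectral sequence, $\Ext^2(\Omega_T,\OO_T)=0$ and
$\Ext^1(\Omega_T,\OO_T)$ surjects onto $H^0(\OO_{\PP^1}(12))$.

\smallskip\noindent\textit{Embedded deformations.}
Let $N$ be the normal bundle of $T$. The conormal sequence gives
$$H^0(N)\to\Ext^1(\Omega_T,\OO_T)\to H^1(\Theta_{\PP(V)}|_T)\to H^1(N)\to0.$$
By the Euler sequence and Proposition \ref{bundle}, the third term is
$H^2(\OO_T)=\CC$. The second map is Serre dual to
$H^1(\Omega_{\PP(V)}|_T)\to H^1(\Omega_T)$. This map is nonzero, since the
hyperplane class has nonzero image in $H^1(\Omega_S)$. Therefore $H^1(N)=0$, and
the Hilbert scheme is smooth at the local complete intersection $T$. The first
map has a one-dimensional cokernel, and $H^0(\OO_{\PP^1}(12))$ is an irreducible
representation of $\SL_2$. So $H^0(N)\to H^0(\OO_{\PP^1}(12))$ is surjective.

\smallskip\noindent\textit{Smoothing.}
Choose $\beta\in H^0(\OO_{\PP^1}(12))$ with simple zeros. Choose an embedded
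deformation $\mathcal X\to\Delta$ of $T$ over a smooth curve, with local
parameter $\tau$, whose tangent vector maps to $\beta$. Near a point of $\Gamma$
the family has an analytic equation
$$\eta^2-\xi^3+\tau h(\xi,\eta,u,\tau)=0,\qquad h(0,0,u,0)=\beta(u).$$
At a singular point of a fibre with $\tau\neq0$ we have $\partial_uh=0$,
$\eta=O(|\tau|)$ and $\xi=O(|\tau|^{1/2})$, and hence $h=O(|\tau|^{1/2})$. A
limit of such points would be a double zero of $\beta$. So the nearby fibres are
smooth, and they are $K3$ surfaces by Lemma \ref{local}.

\smallskip\noindent\textit{Primitivity.}
After shrinking $\Delta$, the total space is smooth outside the twelve zeros of
$\beta$. Suppose that $\OO(1)$ has an $m$-th root on the geometric generic
fibre. The root is unique, because the Picard group is torsion free. So it is
Galois invariant, and it descends to the generic fibre by Tsen's theorem. Extend
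it to a line bundle $\mathcal M$ on the smooth locus of $\mathcal X$. All fibres
are integral, so $\mathcal M^m\cong\OO(1)$ after shrinking $\Delta$ again. A
general tangent line of $\Gamma$ lies in this smooth locus and has degree $1$.
Hence $m=1$.

\smallskip
Every small deformation of such a smooth fibre, as a polarized surface, embeds
in $\PP(V)$. Since the moduli space of $K3$ surfaces of genus $g$ is
irreducible, the component through $[T]$ dominates it.
\end{proof}

\begin{corollary}\label{family}
There is an irreducible \'etale neighbourhood $(H,0)$ of $[T]$ in the Hilbert
scheme, with universal family $\mathcal X\to H$, and a vector bundle
$\mathcal E$ on $\mathcal X$ restricting to $E_0$ on $T$, with the following
property. For every $b\in H$ the bundle $E_b$ is simple and globally generated,
with $\det E_b=\OO(1)$, $h^0(E_b)=n$ and $H^1(E_b)=H^2(E_b)=0$. If $X_b$ is a
$K3$ surface of Picard rank one, then $E_b$ is its Mukai bundle of rank $r$.
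\end{corollary}

\begin{proof}
Since $E_0$ is simple and $\omega_T\cong\OO_T$, the trace
$H^2(\mathcal End\,E_0)\to H^2(\OO_T)$ is an isomorphism. At each infinitesimal
step it sends the obstruction to extending the bundle to the obstruction to
extending its determinant. As $H^1(\OO_T)=0$, the determinant is $\OO(1)$, which
extends. So the stack of vector bundles on the fibres is smooth over the Hilbert
scheme at $E_0$, and it has an \'etale local section through that point. The
listed properties hold near $0$ by Proposition \ref{bundle}, semicontinuity and
base change.

On a $K3$ fibre, $E_b$ has Mukai vector $(r,L,s)$, whose square is $-2$. In
Picard rank one, a simple bundle with this vector is stable and is unique
\cite[Proposition 3.14 and Corollary 3.5]{Muk87}.
\end{proof}

By the Mukai bundle of a general $K3$ surface we mean the bundle $E_b$.

\section{Equations of general $K3$ surfaces in Grassmannians}

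\begin{definition}
Let $r\geq2$. For a decomposable $\zeta\in\bigwedge^{r-2}U$ and $a,b\in U$,
write $[\zeta ab]=\zeta\wedge a\wedge b$. We denote by
$\Pi(U)\subset\Sym^2(\bigwedge^rU)$ the span of the \emph{three-term Pl\"ucker
relations}
\begin{equation}\label{three term}
[\zeta ab][\zeta cd]-[\zeta ac][\zeta bd]+[\zeta ad][\zeta bc],
\qquad a,b,c,d\in U.
\end{equation}
\end{definition}

We first count the quadrics that these relations induce on the span of $T$.

\begin{proposition}\label{count}
Let $g=rs\geq8$ with $2\leq r\leq s$, and let $J\subset\Sym^2V$ be the image of
$\Pi(U)$ under the Wronskian. Then $J$ has codimension at most $4g-2$.
\end{proposition}

\begin{proof}
Give $x_i$ weight $i$. We have
$$\Sym^2V=\bigoplus_{j=0}^{\lfloor g/2\rfloor}W_j,$$
where $W_j$ is the irreducible representation of dimension $2g-4j+1$ and its
lowest weight is $2j$. The subspace $J$ is a subrepresentation, and
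$\dim W_0+\dim W_1=4g-2$. So it suffices to prove that $W_j\subset J$ for
$2\leq j\leq g/2$.

Fix such a $j$. The raising operator $R$ acts by $Rx_i=(g-i)x_{i+1}$. Every
vector of weight $2j$ in $\bigoplus_{i\neq j}W_i$ lies in the image of $R$.
Hence it is enough to find an element of $J$ of weight $2j$ outside that image.

The monomials of weight $2j$ are $m_e=x_{j-e}x_{j+e}$ for $0\leq e\leq j$. The
image of $R$ in this weight is spanned by
$$R(x_{j-e-1}x_{j+e})=(g-j+e+1)\,m_e+(g-j-e)\,m_{e+1},\qquad 0\leq e<j.$$
It is therefore killed by the functional $\varphi$ with
$\varphi(m_e)=\varphi_e$, where
$$\varphi_0=1,\qquad \varphi_{e+1}=-\frac{g-j+e+1}{g-j-e}\,\varphi_e.$$
The numbers $\varphi_e$ alternate in sign and increase strictly in absolute
value.

Take integers $a<b<c<d$ in $[0,n-1]$ and a subset $I\subset[0,n-1]$ of size
$r-2$ avoiding them. Apply \eqref{three term} to
$\zeta=\bigwedge_{i\in I}z^i$ and $z^a,z^b,z^c,z^d$. Sorting the exponents in
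each bracket multiplies the three products by the same sign. By
\eqref{wronskian}, if the resulting quadric has weight $2j$, then up to sign it
is
\begin{equation}\label{quadric}
q=\alpha\,m_{e_1}-(\alpha+\gamma)\,m_{e_2}+\gamma\,m_{e_3},
\qquad \alpha,\gamma>0,
\end{equation}
where
$$2e_1=c+d-a-b,\qquad 2e_2=b+d-a-c,\qquad 2e_3=|a+d-b-c|.$$
The coefficients sum to zero because $q$ vanishes at the point
$x_0=\dots=x_g=1$ of $\Gamma$.

\begin{claim}\label{choices}
One can choose $I,a,b,c,d$ so that $q$ has weight $2j$ and $(e_1,e_2,e_3)$ is
$(2,1,0)$, $(3,2,1)$ or $(3,2,0)$.
\end{claim}

Assume the claim. We have
$$\varphi(q)=\alpha(\varphi_{e_1}-\varphi_{e_2})
+\gamma(\varphi_{e_3}-\varphi_{e_2}).$$
In the first case both summands are positive. In the other two cases both are
negative, since $\varphi_1,\varphi_3<0<\varphi_0<\varphi_2$. So
$\varphi(q)\neq0$, and $q$ is not in the image of $R$.
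\end{proof}

\begin{proof}[Proof of Claim \ref{choices}]
Let $\mu=\sum_{i\in I}i+a+b-\binom r2$ be the weight of the first bracket. The
quadric has weight $2j$ exactly when $\mu=j-e_1$.

\begin{enumerate}
\item Let $0\leq l\leq s-2$. Take $a=r-2+l$, $(b,c,d)=(a+1,a+2,a+3)$ and
$I\subset[0,a-1]$. Then $(e_1,e_2,e_3)=(2,1,0)$. As $I$ varies, $\mu$ takes
every value in $[2l,rl]$. For $r=2$ this covers every even $j\leq s$. For
$r\geq3$ these intervals cover $\{0\}\cup[2,r(s-2)]$. Moreover
$j-2\leq r(s-2)$: for $s\geq4$ because $j\leq rs/2$, and for $r=s=3$ because
$j\leq4$. So for $r\geq3$ every $j\neq3$ is covered.

\item For $r\geq3$ and $j=3$, take $(a,b,c,d)=(r-3,r-1,r,r+2)$ and
$I=[0,r-1]\setminus\{a,b\}$. Here $d\leq n-1$ because $s\geq3$. Then $\mu=0$ and
$(e_1,e_2,e_3)=(3,2,0)$.

\item For $r=2$ and $j$ odd, take $a=(j-3)/2$ and $(b,c,d)=(a+1,a+2,a+5)$. Then
$\mu=j-3$ and $(e_1,e_2,e_3)=(3,2,1)$. The condition $d\leq n-1$ reads
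$j\leq2s-5$. It holds because $j\leq s$, $j$ is odd and $s\geq4$.\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{K3}
Let $g=rs\geq8$ with $2\leq r\leq s$. Let $(X,L)$ be a general $K3$ surface of
genus $g$, let $E$ be its Mukai bundle of rank $r$, and put $U=H^0(E)$.
\begin{enumerate}
\item The map $\lambda:\bigwedge^rU\to H^0(L)$ is surjective and does not vanish
on any nonzero decomposable tensor.
\item The image of $\Pi(U)$ generates $I_X$.
\end{enumerate}
Consequently $E$ presents $X$ as a linear section of $\Gr(U,r)$.
\end{theorem}

\begin{proof}
Consider the family of Corollary \ref{family}. The spaces $U_b=H^0(E_b)$ form a
vector bundle on $H$, and the determinant maps
$\lambda_b:\bigwedge^rU_b\to V$ specialize to the Wronskian at $b=0$. The
conditions in (1) are open and hold at $0$. By Proposition \ref{smoothing} they
hold for general $X$.

Let $J_b\subset\Sym^2V$ be the image of $\Pi(U_b)$. By Proposition \ref{count}
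and semicontinuity of rank, $J_b$ has codimension at most $4g-2$ for general
$b$. It is contained in $(I_{X_b})_2$, since $X_b$ lies on the Grassmannian. By
Saint-Donat \cite{SD74}, a general $K3$ surface of genus $g\geq5$ is
projectively normal and its ideal is generated by quadrics. In particular
$(I_{X_b})_2$ has codimension $h^0(L^2)=4g-2$. Hence $J_b=(I_{X_b})_2$, which
proves (2).
\end{proof}

For $r=2$ the relations \eqref{three term} span the space of $4\times4$
Pfaffians of the matrix $(\lambda(u_i\wedge u_j))$, where $u_i$ runs through a
basis of $U$. This gives the last statement of Theorem \ref{K3 intro}.

\section{Segre varieties through general canonical curves and their syzygy
schemes}

Keep the notation of Theorem \ref{K3}. Let $G$ be the Grassmannian of
$r$-dimensional \emph{subspaces} $P\subset U$, with tautological subbundle
$\mathcal P$ and quotient bundle $\mathcal Q$. By Theorem \ref{K3}(1), the rule
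$P\mapsto\lambda(\bigwedge^rP)$ defines a morphism $\pi:G\to|L|$ with
$\pi^*\OO(1)=\OO_G(1)$. It is finite, and it is surjective because $\dim G=g$.

Fix a general curve $C\in|L|$. Then $C$ is smooth and $\pi$ is \'etale over
$[C]$. The fibre $Z=\pi^{-1}([C])$ is a reduced complete intersection of $g$
hyperplane sections of $G$. For $P\in G$, let $\Pi_P\subset\Pi(U)$ be the span
of the relations \eqref{three term} in which $\zeta\wedge a\wedge b$ spans
$\bigwedge^rP$.

\begin{lemma}\label{petri}
Each $P\in Z$ determines a line bundle $B$ on $C$ with $h^0(B)=s$, $h^1(B)=r$
and bijective Petri map. The image of $\Pi_P$ in $\Sym^2H^0(K_C)$ lies in
$I_{\Sigma_B}$.
\end{lemma}

\begin{proof}
The determinant of $P\otimes\OO_X\to E$ defines the smooth curve $C$. So this
map has rank $r-1$ along $C$, and its cokernel is a line bundle $B$ on $C$.
Taking cohomology gives $H^0(B)=U/P$ and $h^1(B)=r$.

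The kernel of $E|_C\to B$ is generated by $P$ and has determinant
$A=K_C\otimes B^{-1}$. This gives a map $\bigwedge^{r-1}P\to H^0(A)$. The
composition
$${\textstyle\bigwedge^{r-1}}P\otimes U/P\to H^0(A)\otimes H^0(B)\to
H^0(K_C)=H^0(L)/\lambda({\textstyle\bigwedge^r}P)$$
sends $\sigma\otimes c$ to $\lambda(\sigma\wedge c)$. It is the differential of
$\pi$ at $P$, hence an isomorphism. All three spaces have dimension $g$, so the
Petri map is bijective.

In a relation spanning $\Pi_P$, the factor $[\zeta ab]$ maps to zero in
$H^0(K_C)$. The two remaining terms form a $2\times2$ minor of the Petri matrix.
\end{proof}

\begin{lemma}\label{span}
We have $\sum_{P\in Z}\Pi_P=\Pi(U)$.
\end{lemma}

\begin{proof}
Define $\rho:\bigwedge^{r-2}U\otimes\bigwedge^{r+2}U\to\Sym^2(\bigwedge^rU)$ by
$$\rho(\zeta\otimes v_1\wedge\dots\wedge v_{r+2})
=\sum_{i<j}(-1)^{i+j}(\zeta\wedge v_i\wedge v_j)\cdot
(v_1\wedge\cdots\widehat{v_i}\cdots\widehat{v_j}\cdots\wedge v_{r+2}).$$
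For decomposable $\zeta$, the element
$\rho(\zeta\otimes\zeta\wedge a\wedge b\wedge c\wedge d)$ is $\pm2$ times
\eqref{three term}. So $\Pi_P$ is the image under $\rho$ of the fibre at $P$ of
the subbundle
$$\mathcal R={\textstyle\bigwedge^{r-2}}\mathcal P\otimes\det\mathcal P\otimes
{\textstyle\bigwedge^2}\mathcal Q\ \subset\
{\textstyle\bigwedge^{r-2}}U\otimes{\textstyle\bigwedge^{r+2}}U\otimes\OO_G,$$
and $\Pi(U)=\sum_{P\in G}\Pi_P$. A nonzero functional on $\Pi(U)$ that kills
$\Pi_P$ for all $P\in Z$ would give a nonzero section of
$\mathcal R^\vee\otimes\mathcal I_Z$. By the Koszul resolution of
$\mathcal I_Z$, it suffices to show that
\begin{equation}\label{bott}
H^{j-1}(G,\mathcal R^\vee(-j))=0\qquad\text{for }1\leq j\leq g.
\end{equation}

We use Bott's theorem \cite{Bot57}. The bundle $\mathcal R^\vee(-j)$ is
irreducible, with weight
$$(\underbrace{2-j,\dots,2-j}_{r-2},\,1-j,\,1-j\mid1,1,
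\underbrace{0,\dots,0}_{s-2}).$$
Add $(n-1,\dots,1,0)$ to it. If the result has a repeated entry, all cohomology
vanishes. Otherwise the cohomology sits in the degree equal to the number of
increasing pairs of entries. Put $t=s+1-j$, so that $t\leq s$. The entries of
the two blocks form the sets
$$M=\{t,t+1\}\cup[t+3,t+r],\qquad M'=[0,s]\setminus\{s-2\}.$$
Note that $s\geq3$, so $0\in M'$.

Suppose that $M$ and $M'$ are disjoint. Then $t\leq-2$. If all elements of $M$
are negative, the cohomology is in degree $g>j-1$. Otherwise $[t+3,t+r]$
contains a positive integer but not $0$. This forces $t=-2$ and $s-2=1$. Then
$r=s=3$ and $j=6$, and the cohomology is in degree $8\neq j-1$. This proves
\eqref{bott}.
\end{proof}

\begin{theorem}\label{curves}
Let $g=rs\geq8$ with $2\leq r\leq s$. Let $C$ be either a general hyperplane
section of a general $K3$ surface of genus $g$, or a general canonical curve of
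genus $g$. Then $I_C$ is the sum of the ideals $I_{\Sigma_B}$ for
$B\in W^{s-1}_{g-1+s-r}(C)$.
\end{theorem}

\begin{proof}
First let $C\in|L|$ be as above. Since $X$ is arithmetically Cohen--Macaulay,
$I_C$ is the image of $I_X$. By Theorem \ref{K3} and Lemma \ref{span}, it is
generated by the images of the $\Pi_P$ with $P\in Z$. Lemma \ref{petri} gives
the statement for $C$.

The line bundles $B$ used here have bijective Petri maps. So the relative
Brill--Noether scheme is \'etale over the Kuranishi space of $C$ at each of them
\cite[Chapter XXI]{ACG11}. Thus each $B$ deforms, with its sections and those of
$K_C\otimes B^{-1}$, to all nearby curves. The spaces $(I_{\Sigma_B})_2$ and
$(I_C)_2$ form vector bundles, and surjectivity of
$\bigoplus_B(I_{\Sigma_B})_2\to(I_C)_2$ is an open condition. So is generation
of $I_C$ by quadrics. Since $\mathcal M_g$ is irreducible, the statement holds
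for a general curve.
\end{proof}

\begin{definition}\label{syzygy scheme}
Let $Y\subset\PP(V)$ be a nondegenerate projectively normal variety. Its space
of $p$-th linear syzygies is
$$K_{p,1}(Y)=\ker\big({\textstyle\bigwedge^{p-1}}V\otimes(I_Y)_2\to
{\textstyle\bigwedge^{p-2}}V\otimes(I_Y)_3\big).$$
Let $Q_p(Y)\subset(I_Y)_2$ be the image of the contraction
$\bigwedge^{p-1}V^*\otimes K_{p,1}(Y)\to(I_Y)_2$. The \emph{$p$-th syzygy
scheme} $\operatorname{Syz}_p(Y)$ is the subscheme defined by $Q_p(Y)$.
\end{definition}

Contraction also gives maps $c_p:V^*\otimes K_{p+1,1}(Y)\to K_{p,1}(Y)$, which
encode the differentials in the linear strand of the minimal resolution. Hence
$Q_{p+1}(Y)\subset Q_p(Y)$, with equality when $c_p$ is surjective.

\begin{corollary}\label{syz}
Let $Y$ be a general canonical curve or a general $K3$ surface of genus
$g\geq5$, $g\neq6$. Then $Q_p(Y)$ generates $I_Y$ for all
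$1\leq p\leq\lfloor g/2\rfloor-1$.
\end{corollary}

\begin{proof}
Put $k=\lfloor g/2\rfloor$. Since $I_Y$ is generated by quadrics, it suffices to
show that $Q_{k-1}(Y)=(I_Y)_2$.

Suppose that $g=2k\geq8$, and let $C$ be a curve as in Theorem \ref{curves} with
$(r,s)=(2,k)$. Each $\Sigma_B$ is defined by the $2\times2$ minors of a generic
$2\times k$ matrix. The Eagon--Northcott complex shows that
$K_{k-1,1}(\Sigma_B)\neq0$. So $Q_{k-1}(\Sigma_B)$ is a nonzero
$\mathrm{GL}_k$-invariant subspace of the irreducible representation
$(I_{\Sigma_B})_2\cong\bigwedge^2\CC^k$, and hence is the whole space. As
$K_{k-1,1}(\Sigma_B)\subset K_{k-1,1}(C)$, Theorem \ref{curves} gives
$Q_{k-1}(C)=(I_C)_2$.

If $C$ is a hyperplane section of $X$, restriction gives isomorphisms
$K_{k-1,1}(X)\cong K_{k-1,1}(C)$ and $(I_X)_2\cong(I_C)_2$. The image of
$Q_{k-1}(X)$ contains $Q_{k-1}(C)$, so $Q_{k-1}(X)=(I_X)_2$.

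Suppose now that $g=2k+1$. This case is a formal consequence of Voisin's theorem
\cite{Voi05}, by which the minimal resolution $F_\bullet$ of the coordinate ring
of $Y$ is pure, with $F_p$ generated by $K_{p,1}(Y)$ for $1\leq p\leq k-1$. If
$c_p$ were not surjective for some $1\leq p\leq k-2$, a basis element of
$F_p^\vee$ would map to zero in $F_{p+1}^\vee$. This is impossible: the
coordinate ring is Cohen--Macaulay, so $F_\bullet^\vee$ is a minimal resolution
of the canonical module. Hence $Q_{k-1}(Y)=Q_1(Y)=(I_Y)_2$.
\end{proof}

\begin{remark}\label{sharp}
The composite genera $4$ and $6$ are true exceptions. In genus $4$ the ideals of
$X$ and $C$ have a cubic generator. In genus $6$ both lie on six independent
quadrics, while $\Gr(\CC^5,2)$ lies on five. The five scrolls of a general curve
of genus $6$ all contain the quintic del Pezzo surface through it, and this
surface is $\operatorname{Syz}_2(C)$.
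\end{remark}

\end{document}
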